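# Halving hyperplanes and the crossing number of complete complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Eckhoff–Linhart–Welzl conjecture predicts that neighborly configurations maximize the complexity of the $(\le k)$-sublevel in arrangements of $n$ hemispheres in $S^d$, for all $k\le\lfloor\frac{n-d-2}{2}\rfloor$. For the largest admissible $k$, its vertex case says that neighborly configurations have the fewest *halving hyperplanes*. We prove this case in every dimension $d$, for all $n\ge4^d$. In particular, this determines the exact minimum number of halving hyperplanes of $n\ge 4^d$ points in general position in $\mathbb R^d$. For $n-d=2p$, the minimum is
$$\binom{\lfloor n/2\rfloor}{p}\binom{\lfloor (n-1)/2\rfloor}{p}.$$
For the same parameters, we show that this number is the crossing number of the complete $(p-1)$-dimensional complex on $n$ vertices in $\mathbb R^{2p-2}$, as predicted by the higher-dimensional Harary–Hill conjecture.

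The proof uses the polynomial method over a field of characteristic $2$. It does not require the evaluation map to be injective: we enlarge the space of test functions and show that the enlargement compensates for the kernel.

## 1 Introduction

This paper concerns two extremal problems linked by Gale duality: counting vertices in sublevels of arrangements, and counting crossings in drawings of simplicial complexes.

Let $V=\{v_1,\dots,v_n\}\subset\mathbb R^{d+1}$, $d\geq 1$, be a vector configuration in general position, meaning that any $d+1$ of the vectors are linearly independent. The hemispheres $\{x\in S^d:\langle v_i,x\rangle>0\}$ form a simple arrangement $\mathcal A(V)$. Each face has a *signature* $F\in\{-1,0,+1\}^n$, which records the signs of $\langle v_i,x\rangle$. We write $F_-,F_0,F_+$ for the corresponding subsets of $[n]$ and call $|F_-|$ the *level* of the face.

As in [SW25a], $f_{s,k}(V)$ is the number of faces with $|F_0|=s$ and level $k$, and $f_{s,\le k}:=\sum_{i\le k}f_{s,i}$. The configuration is *neighborly* if every set of at most $\lfloor d/2\rfloor$ indices is the zero set of a face of level $0$. An example is the *cyclic* configuration $V_{\rm cyclic}$, given by $v_i=(1,i,\dots,i^d)$.

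### 1.1 Halving Hyperplanes and Sublevels

The following conjecture would extend McMullen's Upper Bound Theorem [McM70], which is the case $k=0$.

**Conjecture 1** (Eckhoff [Eck93], Linhart [Lin94], Welzl [Wel01]). *For $0\le s\le d$ and $0\le k\le\lfloor\frac{n-d-2}2\rfloor$, we have $f_{s,\le k}(V)\le f_{s,\le k}(V_{\rm cyclic})$.*

The vertex case $s=d$ was proved for $d\le2$ by Peck [Pec85] and by Alon and Győri [AG86], and for point sets in $\mathbb R^3$ by Welzl [Wel01]. Wagner [Wag06] proved it in all dimensions up to a factor of $4$. Streltsova and Wagner [SW25a] proved the conjecture for $n=d+4$, where the only level beyond McMullen's theorem is the largest one, $k=1$.

We treat the largest level in all dimensions. A linear hyperplane spanned by $d$ vectors of $V$ is *halving* if the numbers of vectors on its two open sides differ by at most one. Let $h(V)$ be the number of halving hyperplanes. Every other spanned hyperplane contributes exactly one vertex of level at most $\lfloor\frac{n-d-2}2\rfloor$. Hence
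$$f_{d,\le k}(V)=\binom nd-h(V)\qquad\text{for }k=\Big\lfloor\frac{n-d-2}2\Big\rfloor. \tag{1}$$
For fixed $d$, the conjectured value of (1) is $(1-o(1))\binom nd$. A bound that loses a constant factor in (1) therefore says nothing about $h(V)$.

Define
$$X(n,p):=\binom{\lfloor n/2\rfloor}{p}\binom{\lfloor (n-1)/2\rfloor}{p},\qquad 
H(n,d):=\begin{cases}X(n,p)&\text{if }n-d=2p,\\[2pt] \frac{n}{p+1}\,X(n-1,p)&\text{if }n-d=2p+1.\end{cases}$$

**Theorem 2.** *Let $V\subset\mathbb R^{d+1}$ be a configuration of $n\ge4^d$ vectors in general position. Then $h(V)\ge H(n,d)$, with equality if $V$ is neighborly. Thus Conjecture 1 holds for $s=d$, $k=\lfloor\frac{n-d-2}2\rfloor$ and $n\geq 4^d$.*

Replacing points $q_i\in\mathbb R^d$ by the vectors $(1,q_i)$ gives the affine version.

**Corollary 3.** *For $n\ge4^d$, the minimum number of halving hyperplanes of $n$ points in general position in $\mathbb R^d$ is $H(n,d)$. It is attained by points on the moment curve.*

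For comparison, rotating a hyperplane about $d-1$ of the vectors shows that $h(V)\ge\frac1d\binom n{d-1}$. For large $n$, this falls short of $H(n,d)$ by a factor of order $\sqrt d$.

### 1.2 The Crossing Number of Complete Complexes

For $p\ge2$, let $K_n^{(p)}$ be the simplicial complex of all subsets of $[n]$ of size at most $p$. A *drawing* of $K_n^{(p)}$ is a piecewise linear map to $\mathbb R^{2p-2}$ in general position. A *spherical drawing* is given by $n$ points in general position on $S^{2p-2}$ and the geodesic simplices they span.

The number $X(n,2)$ is Hill's value for the crossing number of $K_n$. It was shown to be a lower bound for spherical drawings in [SW25a], and for all drawings by OpenAI [OAI26] (see also [Bal26]). Schaefer and Štefankovič [SŠ26] extended the bound to the number of independent pairs of edges that cross an odd number of times.

Hubard, Ndiaye and Solé-Pi [HNS26] proposed a higher-dimensional Harary–Hill conjecture. They constructed spherical drawings of $K_n^{(p)}$ with $X(n,p)$ crossings and observed that Conjecture 1 would make these optimal among spherical drawings. In the range of Theorem 2, they are optimal among all drawings.

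**Theorem 4.** *Let $p\ge2$, $n>2p$ and $n\ge4^{\,n-2p}$. In every drawing and every spherical drawing of $K_n^{(p)}$, at least $X(n,p)$ pairs of vertex-disjoint $(p-1)$-simplices cross an odd number of times. The bound is attained by the spherical drawings given by Gale duals of neighborly configurations.*

These results do not settle Conjecture 1 in full: smaller $k$, faces other than vertices, and $n<4^d$ are not covered by Theorem 2. Theorem 4 requires $n-2p$ to be at most logarithmic in $n$, so it does not contain the results on graphs just cited.

### 1.3 Van Kampen Families

Both theorems follow from one combinatorial statement. We consider families of unordered pairs $\{\sigma,\tau\}$ of disjoint $p$-subsets of $[n]$, where $p\ge1$. Families are added modulo $2$.

Let $\Gamma_0$ be the family of pairs whose elements alternate between $\sigma$ and $\tau$ in the natural order. For disjoint sets $\sigma,\tau$ with $|\sigma|=p-1$ and $|\tau|=p$, let
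$$\delta(\sigma,\tau):=\big\{\{\sigma\cup a,\tau\}:a\in[n]\setminus(\sigma\cup\tau)\big\}.$$

**Definition 5.** A *van Kampen family* on $[n]$ is a sum of $\Gamma_0$ and any number of families $\delta(\sigma,\tau)$.

The restriction of a van Kampen family to a subset of $[n]$ is again a van Kampen family. Conversely, the sum that defines a family on $[n]$ also defines an extension of it to $[n+1]$.

Put $c_0:=0$ and, for $j\geq 1$,
$$c_j:=(j+1)\left[\binom{2j+1}{j}-1+\binom{j+1}{2}\binom{3j+1}{j-1}\right].$$

**Theorem 6.** *Let $n=2p+d$ with $p,d\ge1$, and let $j=\lfloor\frac{d-1}2\rfloor$. If $p+j\ge c_j$, then every van Kampen family $\Gamma$ on $[n]$ satisfies $|\Gamma|\ge X(n,p)$.*

The essential case is $d=2j+1$, for which we use the following notation. Let $K=\mathbb F_2(t_1,\dots,t_n)$, where the $t_i$ are indeterminates, and let
$$A=K[x_0,\dots,x_j,\;y_0,\dots,y_{j+1}].$$
Write $A_{a,b}$ for the space of forms of degree $a$ in the $x_i$ and degree $b$ in the $y_i$. Put
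$$x(z)=\sum_{i=0}^{j}x_iz^i,\qquad y(z)=\sum_{i=0}^{j+1}y_iz^i,\qquad x(z)y(z)=\sum_{i=0}^{d}w_iz^i.$$
For a linear functional $\lambda$ and a linear form $\ell$, let $\lambda_\ell$ be the functional $g\mapsto\lambda(\ell g)$.

**Definition 7.** A pair of subspaces $Z\subseteq A_{p,p}^*$ and $R\subseteq A_{p,p-1}^*$ is *admissible* if every $\lambda\in Z$ has the following two properties:

1. $\lambda_{y_i}\in R$ for $0\le i\le j+1$.
2. $\lambda$ vanishes on all monomials of degree $p$ in $w_0,\dots,w_d$.

**Proposition 8.** *Let $n=2p+2j+1$. For every van Kampen family $\Gamma$ on $[n]$, there is an admissible pair $(Z,R)$ such that*
$$|\Gamma|\ \ge\ \binom{p+j}{j}^2+\dim R-\dim Z .$$

**Proposition 9.** *If $p+j\ge c_j$, then every admissible pair satisfies $\dim Z\le\dim R$.*

*Proof of Theorem 6.* If $d=2j+1$, then $X(n,p)=\binom{p+j}j^2$, and the two propositions give the claim.

If $d=2j+2$, apply the odd case to the $n$ restrictions of $\Gamma$ to $n-1$ elements. Each pair of $\Gamma$ belongs to exactly $d$ of them. Hence
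$$|\Gamma|\ge\frac nd\binom{p+j}j^2=\binom{p+j+1}{j+1}\binom{p+j}{j}=X(n,p).\qquad\square$$

**Remark 10** (Origin of the methods). Evaluating polynomials at crossings with Vandermonde weights, and gaining a factor of $2$ from an isotropic subspace, is the method of [OAI26]. We use it in the characteristic $2$ form of [SŠ26], where the case $p=1$ of Lemma 13 essentially appears.

The use of linear independence over the subfield of squares comes from the anisotropy method of Papadakis and Petrotou [PP20]; see also [APP21]. A connection between anisotropy and the van Kampen class is developed in [LR26]. The proof of Proposition 9 uses ideas from Green's hyperplane restriction theorem [Gre89] and from Bayer and Stillman [BS87].

The new step is the extra variable $y_{j+1}$. It produces the term $\dim R$ in Proposition 8, which by Proposition 9 compensates for the kernel $Z$.

## 2 Bounding the Numbers of Halving Hyperplanes and Crossings

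For $n-d=2p$, let $\Gamma(V)$ be the family of pairs $\{F_-,F_+\}$, where $F$ ranges over the vertices of level $p$ in $\mathcal A(V)$. Then $|\Gamma(V)|=h(V)$.

**Lemma 11.** *$\Gamma(V)$ is a van Kampen family.*

*Proof.* First take the *cocyclic* configuration $v_i=(-1)^i(1,i,\dots,i^d)$. A vertex with zero set $B$ has the signs of $\pm(-1)^i\prod_{b\in B}(i-b)$. These signs alternate along $[n]\setminus B$, so $\Gamma(V)=\Gamma_0$.

Any two configurations in general position are connected by a finite sequence of *mutations* [SW25b, Sec. 3]. In a mutation, the great spheres indexed by a set $C$ of size $d+1$ pass through a common antipodal pair $\pm q$. For each $a\in C$, the two vertices with zero set $C\setminus a$ change their sign at $a$. No other sign of a vertex changes.

Let $\sigma$ and $\tau$ be the negative and positive sets of $q$, so that $|\sigma|+|\tau|=2p-1$. Replacing $q$ by $-q$ if necessary, assume $|\sigma|<|\tau|$. For each $a\in C$, the vertex near $q$ with zero set $C\setminus a$ switches between the partitions $(\sigma\cup a,\tau)$ and $(\sigma,\tau\cup a)$. Thus $\Gamma(V)$ changes by $\delta(\sigma,\tau)$ if $|\sigma|=p-1$, and is unchanged otherwise. $\square$

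The next lemma is well known; we include the short argument.

**Lemma 12.** *If $V$ is neighborly and $n-d=2p$, then $h(V)=X(n,p)$.*

*Proof.* Every subconfiguration of $m>d$ vectors is neighborly. By the Upper Bound Theorem, its number of vertices of level $0$ depends only on $m$ and $d$. Summing over these subconfigurations determines
$$\sum_k\binom{n-d-k}{m-d}f_{d,k}(V)\qquad(d<m\le n).$$
For $m=d$, this sum equals $2\binom nd$. The resulting linear system is triangular, so all neighborly configurations have the same numbers $f_{d,k}$.

We may therefore take $V=V_{\rm cyclic}$. A $d$-subset of $[n]$ leaves $d+1$ possibly empty gaps, which lie alternately on the two sides of its hyperplane. The hyperplane is halving if and only if the gaps of each parity have total size $p$. Hence
$$h(V)=\binom{p+\lfloor d/2\rfloor}{p}\binom{p+\lfloor (d-1)/2\rfloor}{p}=X(n,p).\qquad\square$$

*Proof of Theorem 2.* Put $p=\lfloor\frac{n-d}2\rfloor$ and $j=\lfloor\frac{d-1}2\rfloor$. By Appendix A, the assumption $n\ge4^d$ gives $p+j\ge c_j$.

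If $n-d=2p$, the theorem follows from Theorem 6 and Lemmas 11 and 12.

Suppose that $n-d=2p+1$. A hyperplane is halving for $V\setminus v_i$ exactly when it is halving for $V$ and has $v_i$ on its larger side. Hence
$$(p+1)\,h(V)=\sum_{i=1}^n h(V\setminus v_i)\ge n\,X(n-1,p).$$
If $V$ is neighborly, then so is each $V\setminus v_i$, and equality holds. The last assertion of the theorem follows from (1). $\square$

*Proof of Theorem 4.* Put $d=n-2p$. By Appendix A, Theorem 6 applies.

Associate with each drawing the family of pairs of vertex-disjoint $(p-1)$-simplices that cross an odd number of times. Van Kampen's lemma states that the families of any two drawings differ by a sum of families $\delta(\sigma,\tau)$ [vK32; see also FKT94]. For the linear drawing on the moment curve in $\mathbb R^{2p-2}$, this family is $\Gamma_0$. Every drawing therefore gives a van Kampen family, and the bound follows.

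Now take a spherical drawing, and let $V\subset\mathbb R^{d+1}$ be the Gale dual of its vertex set. Disjoint simplices $\sigma,\tau$ cross, necessarily once, if and only if there is a linear dependency with negative set $\sigma$ and positive set $\tau$. By Gale duality [SW25a, Sec. 3], this means $\{\sigma,\tau\}\in\Gamma(V)$. The drawing thus has exactly $h(V)$ crossings, and Theorem 2 applies. $\square$

## 3 A Weighted Van Kampen Identity

From now on, $d=2j+1$ and $n=2p+d$. Let $E=[n+1]$, let $u=t_{n+1}$ be a further indeterminate, and put $K^+=K(u)$. For $S,T\subseteq E$, write
$$t^S=\prod_{a\in S}t_a,\qquad \Delta(S)=\prod_{\{a,b\}\subseteq S,\ a\ne b}(t_a+t_b),\qquad [S,T]=\prod_{a\in S,\ b\in T}(t_a+t_b).$$
For disjoint $S$ and $T$, we have $\Delta(S\cup T)=\Delta(S)\Delta(T)[S,T]$.

Let $\mathcal P$ be the $K^+$-space of symmetric polynomials in $z_1,\dots,z_p$ of degree at most $d$ in each variable. It has dimension $\binom{p+d}d$. For $f\in\mathcal P$ and a $p$-set $\sigma\subseteq E$, let $f(\sigma)$ be the value of $f$ at $(t_a)_{a\in\sigma}$.

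For a $d$-subset $S\subseteq[p+d]$, put
$$f_S=\prod_{i=1}^p\prod_{a\in S}(z_i+t_a).$$
Among the $p$-subsets of $[p+d]$, the polynomial $f_S$ is nonzero only at the complement of $S$. Consequently, the $f_S$ form a basis of $\mathcal P$, and an element of $\mathcal P$ that vanishes on all $p$-subsets of $E$ is zero.

**Lemma 13.** *Let $\Gamma^+$ be a van Kampen family on $E$, and let $\Phi\in\mathcal P\otimes\mathcal P$ be invariant under exchanging the two factors. Then*
$$\sum_{\{\sigma,\tau\}\in\Gamma^+}\Delta\big(E\setminus(\sigma\cup\tau)\big)\,\Phi(\sigma,\tau)
=\Delta(E)\sum_{\rho\subseteq E,\ |\rho|=p}t^\rho\,\frac{\Phi(\rho,\rho)}{[\rho,E\setminus\rho]^2}. \tag{2}$$

*Proof.* Let $\sigma,\tau$ be disjoint, with $|\sigma|=p-1$ and $|\tau|=p$. The set $C=E\setminus(\sigma\cup\tau)$ has $d+2$ elements. For every $\Psi\in\mathcal P\otimes\mathcal P$,
$$\sum_{a\in C}\Delta(C\setminus a)\,\Psi(\sigma\cup a,\tau)=0. \tag{3}$$
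Indeed, the sum is the determinant with rows $(1,t_a,\dots,t_a^d,\Psi(\sigma\cup a,\tau))$, $a\in C$. Its last column is a linear combination of the others.

By (3), the left side of (2) does not depend on $\Gamma^+$. We may thus assume that $\Gamma^+$ is the alternating family $\Gamma_0$ on $E$. By linearity, two cases remain.

*Case 1: $\Phi=f_S\otimes f_T+f_T\otimes f_S$.* The right side of (2) is zero. The left side is the sum of $\Delta(E\setminus(\sigma\cup\tau))f_S(\sigma)f_T(\tau)$ over all *ordered* alternating pairs $(\sigma,\tau)$.

Take $\Psi=f_S\otimes f_T$, and add the relations (3) over all $(\sigma',\tau)$ such that $\sigma'$ has exactly one element in each of the $p-1$ gaps between consecutive elements of $\tau$. An ordered pair $(\sigma,\tau)$ occurs only if $\sigma$ meets all these gaps. It occurs twice if one gap contains two elements of $\sigma$. Otherwise it occurs once, and this happens exactly for the alternating pairs. So the left side is zero as well.

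*Case 2: $\Phi=f_S\otimes f_S$.* Put $E'=E\setminus S$, so that $|E'|=2p+1$. On both sides of (2), only subsets of $E'$ contribute.

For each $a\in E'$, exactly one alternating pair has union $E'\setminus a$. Its contribution is
$$\Delta(S\cup a)\,[S,E'\setminus a]=\Delta(S)[S,E']=\Delta(E)/\Delta(E').$$
Since $|E'|$ is odd, the left side equals $\Delta(E)/\Delta(E')$. The right side is
$$\Delta(E)\sum_{\rho\subset E'}\frac{t^\rho}{[\rho,E'\setminus\rho]^2}
=\frac{\Delta(E)}{\Delta(E')^2}\sum_{\rho\subset E'}t^\rho\,\Delta(\rho)^2\,\Delta(E'\setminus\rho)^2 .$$
In characteristic $2$, the last sum is the Laplace expansion of the Vandermonde determinant $\Delta(E')$ along its $p$ columns with odd exponents. The two sides therefore agree. $\square$

## 4 Enlarging the Space of Test Functions

In this section we prove Proposition 8. Fix a van Kampen family $\Gamma$ on $[n]$, and extend it to a van Kampen family $\Gamma^+$ on $E$. Let $\vec\Gamma$ be the set of the $2|\Gamma|$ ordered pairs $(\sigma,\tau)$ with $\{\sigma,\tau\}\in\Gamma$. Put
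$$m(\sigma,\tau)=\prod_{a\in\sigma}y(t_a)\prod_{a\in\tau}x(t_a).$$
Functionals over $K$ are extended $K^+$-linearly whenever $u$ occurs.

The pairs of $\Gamma^+$ that involve $n+1$ define a bilinear form $\psi\colon A^*_{p,p-1}\times A^*_{p-1,p}\to K$ by
$$\psi(\varphi,\varphi')=\sum_{(\sigma,\tau)}\Delta\big([n]\setminus(\sigma\cup\tau)\big)\,\varphi(m(\sigma,\tau))\,\varphi'(m(\tau,\sigma)).$$
The sum runs over all $\sigma,\tau\subseteq[n]$ with $\{\sigma\cup\{n+1\},\tau\}\in\Gamma^+$. Note that $\psi$ does not depend on $u$.

Let $\lambda\in A_{p,p}^*$. The expression $\lambda(m(\sigma,\tau))\,\lambda(m(\tau,\sigma))$ is given by a polynomial of degree at most $j+(j+1)=d$ in each of its $2p$ arguments. It has the symmetries required in Lemma 13, which gives
$$\begin{aligned}
&\sum_{\{\sigma,\tau\}\in\Gamma}\Delta\big(E\setminus(\sigma\cup\tau)\big)\,\lambda(m(\sigma,\tau))\,\lambda(m(\tau,\sigma))+\psi(\lambda_{y(u)},\lambda_{x(u)})\\
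&\qquad=\Delta(E)\sum_{\rho}t^\rho\left(\frac{\lambda(m(\rho,\rho))}{[\rho,E\setminus\rho]}\right)^2 .
\end{aligned}\tag{4}$$
The right side is additive in $\lambda$. Adding the instances of (4) for $\lambda$, $\mu$ and $\lambda+\mu$, we obtain
$$\sum_{(\sigma,\tau)\in\vec\Gamma}\Delta\big(E\setminus(\sigma\cup\tau)\big)\,\lambda(m(\sigma,\tau))\,\mu(m(\tau,\sigma))
=\psi(\lambda_{y(u)},\mu_{x(u)})+\psi(\mu_{y(u)},\lambda_{x(u)}). \tag{5}$$
Both sides of (5) are polynomials in $u$ of degree at most $d$.

Define the $K$-vector spaces
$$R=\{\varphi\in A^*_{p,p-1}:\psi(\varphi,\cdot)=0\},\qquad \Lambda=\{\lambda\in A_{p,p}^*:\lambda_{y_{j+1}}\in R\}.$$
Let $Z$ be the kernel of the evaluation map
$$\operatorname{ev}\colon\Lambda\to K^{\vec\Gamma},\qquad \lambda\mapsto\big(\lambda(m(\sigma,\tau))\big)_{(\sigma,\tau)\in\vec\Gamma}.$$

**Lemma 14.** *$\dim\operatorname{ev}(\Lambda)\le|\Gamma|$.*

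*Proof.* The bilinear form
$$\langle e,e'\rangle=\sum_{(\sigma,\tau)\in\vec\Gamma}\Delta\big([n]\setminus(\sigma\cup\tau)\big)\,e_{\sigma,\tau}\,e'_{\tau,\sigma}$$
on $K^{\vec\Gamma}$ is nondegenerate. For $\lambda,\mu\in\Lambda$, the coefficient of $u^d$ in (5) gives
$$\langle\operatorname{ev}\lambda,\operatorname{ev}\mu\rangle=\psi(\lambda_{y_{j+1}},\mu_{x_j})+\psi(\mu_{y_{j+1}},\lambda_{x_j})=0.$$
So $\operatorname{ev}(\Lambda)$ is contained in its own orthogonal complement, in a space of dimension $2|\Gamma|$. $\square$

**Lemma 15.** *The pair $(Z,R)$ is admissible.*

*Proof.* Let $\lambda\in Z$. Define $P\in A_{p-1,p}[u]$ and $Q\in A_{p,p-1}[u]$ by requiring
$$\varphi'(P)=\psi(\lambda_{y(u)},\varphi'),\qquad \varphi(Q)=\psi(\varphi,\lambda_{x(u)})$$
for all $\varphi'$ and $\varphi$. Since $\lambda_{y_{j+1}}\in R$, we have $\deg_uP\le j$.

The left side of (5) vanishes for every $\mu\in A_{p,p}^*$. Hence
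$$x(u)\,P=y(u)\,Q\qquad\text{in }A[u].$$
The polynomial $y(u)$ is irreducible and does not divide $x(u)$, so it divides $P$. As $\deg_u y(u)=j+1$, this forces $P=0$. Comparing coefficients of $u$ gives $\lambda_{y_i}\in R$ for all $i$, which is Property 1.

Both terms on the left side of (4) now vanish. The squarefree monomials $t^\rho$ are linearly independent over the field $\mathbb F_2(t_1^2,\dots,t_{n+1}^2)$ of squares in $K^+$. Therefore $\lambda(m(\rho,\rho))=0$ for every $p$-set $\rho\subseteq E$.

In other words, the polynomial $\lambda\big(\prod_{i=1}^px(z_i)y(z_i)\big)\in\mathcal P$ vanishes on all $p$-subsets of $E$, so it is zero. Its coefficients are the values $\lambda(w_{i_1}\cdots w_{i_p})$. This is Property 2. $\square$

*Proof of Proposition 8.* The map $\lambda\mapsto\lambda_{y_{j+1}}$ from $A_{p,p}^*$ to $A_{p,p-1}^*$ is surjective, because it is dual to multiplication by $y_{j+1}$. Its kernel has dimension $\dim A_{p,p}-\dim A_{p,p-1}=\binom{p+j}j^2$. Hence $\dim\Lambda=\binom{p+j}j^2+\dim R$.

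By Lemma 14, $|\Gamma|\ge\dim\Lambda-\dim Z$. By Lemma 15, the pair $(Z,R)$ is admissible. $\square$

## 5 The Dimension Inequality for Admissible Pairs

It remains to prove Proposition 9. We encode $(Z,R)$ as two consecutive degrees of a graded module. Property 2 makes this module vanish $j$ degrees later. For large $p$, we show that this is impossible if its Hilbert function increases from degree $p-1$ to degree $p$.

Put $\beta=j+1$ and $\mathsf S=K[y_0,\dots,y_\beta]$. Then $\mathsf F=\bigoplus_bA_{p,b}$ is a free graded $\mathsf S$-module generated in degree $0$.

Given an admissible pair, let $I\subseteq \mathsf F$ be the submodule generated by the annihilators $R^\perp\subseteq \mathsf F_{p-1}$ and $Z^\perp\subseteq \mathsf F_p$. Put $M=\mathsf F/I$. Property 1 says that $\mathsf S_1R^\perp\subseteq Z^\perp$. Consequently,
$$\dim M_{p-1}=\dim R,\qquad\dim M_p=\dim Z,\qquad I_{b+1}=\mathsf S_1I_b\quad(b\ge p). \tag{6}$$

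**Lemma 16.** *$M_{p+j}=0$.*

*Proof.* For a polynomial $f$ over a commutative ring, let $c(f)$ be the ideal generated by its coefficients. The Dedekind–Mertens lemma [Nor59] states that
$$c(f)^{j+1}c(g)=c(f)^j\,c(fg)\qquad\text{whenever }\deg g\le j.$$
Apply it to $f=y(z)$ and $g=x(z)$. If $W$ denotes the span of $w_0,\dots,w_d$, we get $A_{1,j+1}=W A_{0,j}$. Iterating gives $A_{p,p+j}=W^pA_{0,j}$. By Property 2, $W^p\subseteq I_p$. $\square$

Now extend scalars to $K^+$, keeping the same notation, and put $L=y(u)$. Let $N$ and $\bar M$ be the kernel and cokernel of multiplication by $L$ on $M$:
$$N_b=\{g\in M_b:Lg=0\},\qquad \bar M_b=M_b/LM_{b-1}.$$
Both are modules over $\bar{\mathsf S}=\mathsf S/(L)\cong K^+[y_1,\dots,y_\beta]$. The first of the next two lemmas is a weak form of Green's theorem, for this particular linear form.

**Lemma 17.** *For $b\ge1$, we have $\dim\bar M_b\le\frac{\beta}{b+\beta}\dim M_b$.*

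*Proof.* Work over $K$, and regard $u$ as a coordinate on $\mathbb P^1_K$. There is an exact sequence
$$0\to\mathcal O(-\beta)\xrightarrow{\ y(u)\ }\mathsf S_1\otimes\mathcal O\to\mathcal O(1)^{\oplus\beta}\to0 .$$
The second map is given by the functionals $y_{i+1}^*+u\,y_i^*$ for $0\le i<\beta$, which, after homogenization, are independent at every point of $\mathbb P^1$. Taking symmetric powers shows that the cokernel of
$$y(u)\colon \mathsf F_{b-1}\otimes\mathcal O(-\beta)\to \mathsf F_b\otimes\mathcal O$$
is a direct sum of copies of $\mathcal O(b)$.

Let $\mathcal E$ be the image of $\mathsf F_{b-1}\otimes\mathcal O(-\beta)$ in $M_b\otimes\mathcal O$, and let $\mathcal Q$ be the quotient. The rank of $\mathcal Q$ is $q=\dim\bar M_b$. The sheaves $\mathcal E(\beta)$ and $\mathcal Q(-b)$ are globally generated, so their degrees are nonnegative. Therefore
$$0=\deg\mathcal E+\deg\mathcal Q\ge-\beta(\dim M_b-q)+bq.\qquad\square$$

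**Lemma 18.** *For $b\ge p$, we have $\dim\big(N_b/\bar{\mathsf S}_1N_{b-1}\big)\le\binom\beta2\dim\bar M_{b-1}$.*

*Proof.* Let indices $a,a'$ range over $1,\dots,\beta$. Consider tuples $(g_a,h_{aa'})$ of elements of $\mathsf F_{b-1}$, with $h_{aa'}=h_{a'a}$ and $h_{aa}=0$, such that
$$Lg_a+\sum_{a'}y_{a'}h_{aa'}\in I_b\qquad\text{for all }a. \tag{7}$$
They form a vector space $T$. Multiplying (7) by $y_a$ and summing over $a$ cancels the terms with $h$. Thus $(g_a,h_{aa'})\mapsto\sum_ay_ag_a$ defines a linear map $T\to N_b$.

This map is surjective. Indeed, let $g\in \mathsf F_b$ represent an element of $N_b$. By (6), after changing $g$ by an element of $I_b$, we can write $Lg=\sum_ay_ai_a$ with $i_a\in I_b$. The Koszul complex of $L,y_1,\dots,y_\beta$ on the free module $\mathsf F$ is exact in positive degrees. It supplies a tuple such that $g=\sum_a y_ag_a$ and such that the expression in (7) equals $i_a$.

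Let $T_0\subseteq T$ be the subspace on which every $h_{aa'}$ maps to zero in $\bar M_{b-1}$. Its codimension is at most $\binom\beta2\dim\bar M_{b-1}$. It suffices to show that $T_0$ maps into $\bar{\mathsf S}_1N_{b-1}$.

For a tuple in $T_0$, write $h_{aa'}\equiv Lh'_{aa'}$ modulo $I_{b-1}$, with $h'$ symmetric and zero on the diagonal. Put $g_a'=g_a+\sum_{a'}y_{a'}h'_{aa'}$. Then $Lg'_a\in I_b$ by (7), so $g_a'$ represents an element of $N_{b-1}$. Moreover, $\sum_a y_ag_a'=\sum_a y_ag_a$. $\square$

*Proof of Proposition 9.* If $j=0$, then $Z=0$ by Lemma 16. Let $j\ge1$; the hypothesis then gives $p\geq 2$. Suppose that $\dim M_{p-1}<\dim M_p$, and put
$$\eta=\frac{j+1}{p+j}\dim M_p .$$
By Lemma 17,
$$\dim\bar M_{p-1}<\eta,\qquad \dim N_{p-1}=\dim M_{p-1}-\dim M_p+\dim\bar M_p<\eta .$$

The module $\bar M$ is generated in degree $0$, so $\dim\bar M_{p-1+i}\le\eta\dim\bar{\mathsf S}_i$ for all $i\geq 0$. By Lemma 18, the $\bar{\mathsf S}$-module $N_{\ge p-1}$ is therefore generated by fewer than $\eta$ elements of degree $p-1$, together with at most $\binom\beta2\eta\dim\bar{\mathsf S}_i$ elements of degree $p+i$ for each $i\ge0$.

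By Lemma 16, multiplication by $L^j$ annihilates $M_p$. Hence
$$\begin{aligned}
\dim M_p&\le\sum_{b=p}^{p+j-1}\dim N_b\\
&<\eta\left[\sum_{i=1}^{j}\dim\bar{\mathsf S}_i+\binom\beta2\sum_{i+i'\le j-1}\dim\bar{\mathsf S}_i\,\dim\bar{\mathsf S}_{i'}\right]\\
&=\eta\left[\binom{2j+1}j-1+\binom{j+1}2\binom{3j+1}{j-1}\right]
=\frac{c_j}{p+j}\dim M_p .
\end{aligned}$$
This contradicts $p+j\ge c_j$. Thus $\dim M_p\le\dim M_{p-1}$, which by (6) is the claim. $\square$

**Remark 19.** Proposition 9 needs an exponential threshold. Take $R=A_{p,p-1}^*$, and let $Z$ be the annihilator of $W^p$. This pair is admissible, and
$$\dim Z-\dim R\ge\binom{p+j}j^2-\binom{p+2j+1}{2j+1}.$$
The right side is positive for $j\ge2$ and $p=\binom{2j}j$. Extending Theorems 2 and 4 to all $n$ by this method would thus require more information about the kernel $Z$ than admissibility.

## Appendix A The Remaining Calculation for the Threshold

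Let $n\ge4^d$, $p=\lfloor\frac{n-d}2\rfloor$ and $j=\lfloor\frac{d-1}2\rfloor$. Then $p\ge1$ and
$$p+j\ge\frac{n-3}2\ge2\cdot16^j-\frac32 .$$
We check that this is at least $c_j$. This is clear for $j=0$, so let $j\ge1$.

The binomial theorem gives $\binom{2j+1}j\le4^j$ and $2^{2j+2}\binom{3j+1}{j-1}\le3^{3j+1}$. Hence
$$\frac{c_j}{16^j}\le\frac{j+1}{4^j}+\frac38\,j(j+1)^2\Big(\frac{27}{64}\Big)^j .$$
The first term is at most $\frac12$. Consecutive values of the second term have ratio $\frac{27}{64}\cdot\frac{(j+2)^2}{j(j+1)}$, so that term is largest at $j=3$, where it is less than $1.36$. Therefore $c_j\le1.86\cdot16^j\le2\cdot16^j-2$. $\square$
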